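\documentclass[a4paper,10pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry,cite}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Proposition}[section]
\newcommand{\mH}{\mathcal{H}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\inc}{\mathrm{in}}

\title{Strictly Local Deformations of Charged Fields leading to Asymptotically Complete Scattering of Matter and Radiation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Free Fermi fields on two-dimensional Minkowski space are deformed by multiplication operators on Fock space, using the pairs of deformation functions which are available for \emph{charged} fields \cite{Plaschke}. The masses are arbitrary and may vanish. The degrees of the deformation functions define a graph. If this graph is a Dynkin or extended Dynkin diagram of type $ADE$, we prove that the vacuum is cyclic for the algebra of every double cone and that the scattering states are complete. \\
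This gives local relativistic theories without a mass gap in which massive particles interact with massless radiation and asymptotic completeness holds at all energies. In some of them one massless Boson is scattered into several. The local operators are constructed explicitly.
\end{abstract}

\tableofcontents

\section{Introduction}
A free field can be made interacting by multiplying its creation and annihilation operators with functions of the momenta of all other particles \cite{Lechner12}. The price is that the new field is localized only in wedges. Plaschke \cite{Plaschke} applied this method to a charged field. He noticed that the deformation is then governed by two functions, one for equal and one for opposite charges. Crossing merely exchanges the two, so neither has to be crossing symmetric. He used this freedom to obtain anyonic commutation relations. We will use it to answer a different question.
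\begin{quote}
Is there a local, Poincar\'e covariant quantum field theory in which massive particles interact with massless ones, and in which every state is a scattering state?
\end{quote}
As far as we know, no such theory has been constructed in any dimension. Scattering states in the presence of massless particles are defined in \cite{Buchholz75,Dybalski05}, but this says nothing about their completeness. For Compton scattering, completeness has been proved in a non-relativistic model with an infrared cutoff \cite{FGS}. It also holds for local theories with factorizing S-matrices \cite{Lechner08,AL,Tanimoto14}. There the existence of local operators rests on modular nuclearity or the split property for wedges, which are not available once a massless particle is present. For massless particles alone, interacting \emph{wedge-local} models are constructed in \cite{DT,Tanimoto12,BT13,BT15}. Strict locality is left open in these papers for the models given by inner functions. Finally, local operators can be written down formally as form factor series. For massless models this is done in \cite{DMS,Ponsot}, without control of convergence.

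In this work we answer the question affirmatively in $d=1+1$, for a family of models labelled by $ADE$ graphs (Propositions \ref{main} and \ref{scat}). Plaschke's idea enters in the definition of the models. To obtain their local operators we split every particle, neutral or not, into two parts of opposite \emph{auxiliary} charge. These parts get different deformation functions, which are exchanged by crossing. The result is a Pfaffian formula for operators which anticommute with the fields of two opposite wedges. To sum the series we combine two estimates. One comes from the positivity of a Coulomb energy, which is where the $ADE$ condition enters. The other comes from a cancellation between the auxiliary charges for soft particles, and it replaces the mass gap.

Several ingredients have precedents. The wedge algebras are of the type considered in \cite{LW,Tanimoto12,BT13}. Sums over two states per particle appear in the free field representation of form factors \cite{Lukyanov}, and our formula extends those of Ponsot \cite{Ponsot} for neutral massless models. Kozlowski \cite{Kozlowski} proved convergence of two-point form factor series in the massive sinh-Gordon model by a Coulomb gas analysis. Bostelmann and Cadamuro \cite{BC} showed how a closable form which commutes with wedge-local fields produces local operators. The role of Dynkin diagrams is familiar from the thermodynamic Bethe ansatz \cite{RTV,AhnLeClair}.

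We use the coordinates $u=(t-x)/2$, $v=(t+x)/2$. The translations are $U(u,v)=e^{i(P_uu+P_vv)}$ with $P_u=H+P$ and $P_v=H-P$, and the standard wedges are $W_R=\{u<0<v\}$ and $W_L=-W_R$. The particle species form a finite set $I=I_1\sqcup I_2$. Charge conjugation $a\mapsto\bar a$ is an involution preserving $I_1$ and $I_2$, and $\bar a=a$ is allowed. The Hilbert space $\mH$ is the antisymmetric Fock space over $L^2(\R_+,dk)\otimes\C^I$, with vacuum $\Omega$. A particle of species $a$ has momentum
\begin{equation}
(P_u,P_v)=p_a(k):=\begin{cases}(\alpha_ak,\ \beta_a/k), & a\in I_1,\\ (\beta_a/k,\ \alpha_ak), & a\in I_2.\end{cases}
\end{equation}
Here $(\alpha_a,\beta_a)=(\alpha_{\bar a},\beta_{\bar a})$ is either $(1,m_a^2)$ with $m_a\geq0$, or $(0,1)$. So both $I_1$ and $I_2$ may contain massive particles, and massless particles moving in either direction. Boosts act unitarily by $k\mapsto e^\lambda k$ on $I_1$ and by $k\mapsto e^{-\lambda}k$ on $I_2$.

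With the creation and annihilation operators $c^*_a,c_a$ we put $\psi_a(k):=c_a^*(k)$ for $k>0$ and $\psi_a(k):=c_{\bar a}(-k)$ for $k<0$. The fields $\psi_a(f)=\int_\R f(k)\psi_a(k)dk$, $f\in L^2(\R)$, have norm at most $2\|f\|$ and satisfy
\begin{equation}
\{\psi_a(f),\psi_b(g)\}=\delta_{\bar ab}\int_\R f(k)g(-k)\,dk,\qquad U(x)\psi_a(f)U(x)^*=\psi_a(e^{ip_a\cdot x}f).
\end{equation}
Let $H^2_\pm$ be the Hardy spaces of the upper and lower half plane. Let $\Gamma$ be the parity of the particle number, $Z=(1+i\Gamma)/(1+i)$ and $\mM^t:=Z\mM Z^*$. For odd $B$ one has $ZBZ^*=i\Gamma B$. We use the following standard facts \cite{Araki}. On the Fock space of any conjugation invariant set of species, the algebras $\mathcal R_\pm=\{\psi_a(f):f\in H^2_\pm\}''$ have $\Omega$ as a cyclic vector, and $\mathcal R_\mp=(\mathcal R_\pm^t)'$. Throughout, $C$ and $c$ denote positive constants which may change from line to line.

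\section{Deformations with Arbitrary Masses}
\subsection{The Deformed Model}
For $a\in I_1$ and $b\in I_2$ we choose a deformation function $\varphi_{ab}$ subject to three conditions.
\begin{enumerate}[i)]
\item $\varphi_{ab}$ is rational, has modulus one on $\R$ and has no poles in the upper half plane.
\item Crossing exchanges the functions for opposite charges,
\begin{equation}\label{cross}
\varphi_{\bar ab}(z)=\varphi_{a\bar b}(z)=\varphi_{ab}(-z)^{-1}.
\end{equation}
\item There is a sign $\epsilon=\epsilon_{ab}$, unchanged under conjugation of $a$ or $b$, such that $\varphi_{ab}(z)\to1$ as $z^\epsilon\to0$. Unless $\varphi_{ab}\equiv1$, we require $\alpha_a\alpha_b>0$ if $\epsilon=1$, and $\beta_a\beta_b>0$ if $\epsilon=-1$.
\end{enumerate}
In the variable $\log z$, condition ii) is the relation between the functions $R$ and $r$ of \cite{Plaschke}. Condition iii) means that a massless particle decouples when its energy goes to zero. It also implies that massless particles moving in the same direction do not interact.

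Let $D$ be the $I_1\times I_2$ matrix with entries $D_{ab}=\deg\varphi_{ab}$. Our main assumption will be
\begin{equation}\label{ADE}
\|D\|\leq2 .
\end{equation}
Join $a$ and $b$ by $D_{ab}$ edges. Then \eqref{ADE} says that each component of this graph is a Dynkin or extended Dynkin diagram of type $ADE$ \cite{Smith}. The positions of the zeros and the masses are not restricted by it.

Let $S$ be the unitary which multiplies each wave function by $\prod\varphi_{a_ia_j}(k_ik_j)$, where the product runs over all pairs of particles with $a_i\in I_1$ and $a_j\in I_2$. It commutes with the Poincar\'e group. The wedge algebras are
\begin{equation}\label{wedges}
\begin{split}
\mM_L&:=\{\psi_a(f),\ S^*\psi_b(g)S\ :\ a\in I_1,\ b\in I_2,\ f\in H^2_+,\ g\in H^2_-\}'',\\
\mM_R&:=\{S^*\psi_a(g)S,\ \psi_b(f)\ :\ a\in I_1,\ b\in I_2,\ f\in H^2_+,\ g\in H^2_-\}''.
\end{split}
\end{equation}
Their translates by $x$ are denoted by $\mM_L(x)$ and $\mM_R(x)$.

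\subsection{Wedge Duality}
\begin{lemma}\label{duality}
The algebras \eqref{wedges} are boost invariant and have $\Omega$ as a cyclic vector. One has $\mM_L(x)\subset\mM_L$ for $x\in\overline{W_L}$ and $\mM_R(x)\subset\mM_R$ for $x\in\overline{W_R}$. Moreover $\mM_R=(\mM_L^t)'$ and $\mM_L=(\mM_R^t)'$.
\end{lemma}
\begin{proof}
The Hardy spaces are dilation invariant. The function $e^{ip_a(k)\cdot x}$ is bounded in the upper half plane if $a\in I_1$ and $x\in\overline{W_L}$, or if $a\in I_2$ and $x\in\overline{W_R}$. For opposite $x$ it is bounded in the lower half plane. This gives the covariance statements.

Let $\mH^{(1)},\mH^{(2)}\subset\mH$ be the Fock spaces of $I_1$ and $I_2$. On both of them $S=1$. Write $\mM_R=\mathcal A_1\vee\mathcal A_2$, where $\mathcal A_j$ is generated by the fields with species in $I_j$. Then $\mathcal A_2\Omega$ is dense in $\mH^{(2)}$ and $\mathcal A_1\mH^{(2)}$ is total in $\mH$. So $\Omega$ is cyclic for $\mM_R$, and likewise for $\mM_L$.

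Let $a\in I_1$ and fix the species $b_j$ and momenta $l_j$ of all $I_2$ particles. By \eqref{cross}, $S^*\psi_a(g)S$ then acts as $\psi_a(g/\Phi)$ with $\Phi(k)=\prod_j\varphi_{ab_j}(kl_j)$. If $g\in H^2_-$ then $g/\Phi\in H^2_-$, so this operator anticommutes with $\psi_{a'}(f)$ for $a'\in I_1$ and $f\in H^2_+$. The same holds for $I_2$. The remaining pairs of generators obviously anticommute. Hence $\mM_R\subset\widetilde\mM:=(\mM_L^t)'$, and $\Omega$ is cyclic and separating for $\widetilde\mM$.

The algebras \eqref{wedges} do not depend on the masses. We may therefore use the translations belonging to $(\alpha_a,\beta_a)=(1,0)$ for all $a$. Their two lightlike generators are positive and have the kernels $\mH^{(1)}$ and $\mH^{(2)}$. They act half-sidedly on $\widetilde\mM$, so by Borchers' theorem \cite{Borchers} the modular group of $(\widetilde\mM,\Omega)$ rescales them. Hence it preserves both kernels.

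Suppose that $A\in\widetilde\mM$ and $A\Omega\in\mH^{(j)}$. The compression of $A$ to $\mH^{(j)}$ commutes with the twisted $I_j$ generators of $\mM_L$, which are undeformed there. By free duality it is the restriction of some $A_j\in\mathcal A_j$. Then $A\Omega=A_j\Omega$, so $A=A_j$. It follows that the modular group preserves $\mathcal A_1$ and $\mathcal A_2$, and thus $\mM_R$. A modular invariant subalgebra with cyclic vector $\Omega$ is the whole algebra \cite[Theorem IX.4.2]{Takesaki}. So $\mM_R=\widetilde\mM$. The last relation follows from $Z^2=\Gamma$.
\end{proof}

For a double cone $O=(W_R+x)\cap(W_L+y)$ we now define
\begin{equation}\label{net}
\mF(O):=\mM_R(x)\cap\mM_L(y)=\big(\mM_L(x)^t\vee\mM_R(y)^t\big)'.
\end{equation}
This is an isotonous, Poincar\'e covariant and graded local net with positive energy and a unique vacuum. So far, however, its algebras could be trivial.

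\section{Local Operators}
\subsection{Deformation Functions for the Auxiliary Charge}
Write the zeros of $\varphi_{ab}$ as $w=|w|e^{i\gamma_w}$, $0<\gamma_w<\pi$. The derivative of the phase of $\varphi_{ab}(e^\theta)$, divided by $2\pi$, is
\begin{equation}\label{nu}
\nu_{ab}(\theta)=\frac1{2\pi}\sum_w\frac{\sin\gamma_w}{\cosh(\theta-\log|w|)-\cos\gamma_w}.
\end{equation}
For $z\in\C\setminus[0,\infty)$ put, with the principal logarithm and $\epsilon=\epsilon_{ab}$,
\begin{equation}\label{F}
F_{ab}(z):=\exp\Big(-\int_\R\nu_{ab}(\theta)\operatorname{Log}\big(1-(ze^{-\theta})^\epsilon\big)\,d\theta\Big).
\end{equation}
The auxiliary charge takes the values $\tau=\pm$. We define $G^{ab}_{+-}=G^{ab}_{-+}:=F_{ab}$ and
\begin{equation}\label{G}
\big(G^{ab}_{++}(z),\,G^{ab}_{--}(z)\big):=\frac1{F_{\bar ab}(-z)}\cdot
\begin{cases}\big(1,\ \varphi_{ab}(z)\big), & \operatorname{Im}z>0,\\ \big(\varphi_{ab}(z)^{-1},\ 1\big), & \operatorname{Im}z<0.\end{cases}
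\end{equation}

\begin{lemma}\label{Glemma}
Each $G=G^{ab}_{\tau\tau'}$ is holomorphic on $\C\setminus[0,\infty)$ and satisfies
\begin{align}
&G(x+i0)=\varphi_{ab}(x)\,G(x-i0), && x>0,\label{jump}\\
&G^{ab}_{+\tau}(z)\,G^{\bar ab}_{-\tau}(-z)=1=G^{ab}_{\tau+}(z)\,G^{a\bar b}_{\tau-}(-z), && \operatorname{Im}z>0,\label{Gcross}\\
&|G(z)-1|\leq C|z|^{\epsilon/2}(1+|z|^\epsilon)^C.\label{Gbound}
\end{align}
Its boundary values on $\R\setminus\{0\}$ are smooth, with all derivatives bounded by powers of $|x|+|x|^{-1}$.
\end{lemma}
\begin{proof}
The jump of the logarithm in \eqref{F} and condition iii) give \eqref{jump} for $F_{ab}$. For the functions \eqref{G} it is immediate. At a point $-x<0$ the two expressions in \eqref{G} agree, because $F_{\bar ab}$ jumps at $x$ by $\varphi_{\bar ab}(x)=\varphi_{ab}(-x)^{-1}$. The relations \eqref{Gcross} are read off from \eqref{G}.

Since $\nu_{ab}(\theta)\leq Ce^{-|\theta|}$, the exponent in \eqref{F} is $O(|z|^{\epsilon/2})$ for $|z|^\epsilon\leq1$, and $O(\log(2+|z|^\epsilon))$ everywhere. This gives \eqref{Gbound}. The function $\nu_{ab}$ is holomorphic in a strip, with the same decay. Shifting the contour continues $F_{ab}$ from either side into a sector around its cut, with the same bounds. Cauchy's estimates then control the derivatives.
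\end{proof}

\subsection{Commutation Relations}
Let $\mathcal D\subset\mH$ consist of the vectors of finite particle number whose wave functions are smooth and decay, with all derivatives, faster than any power as some $k_j$ tends to $0$ or $\infty$. Let $\mathcal T_+$ be the span of the functions
\[
r(k)\exp\big(-\delta\sqrt{-ik}-\delta/\sqrt{-ik}\,\big),\qquad r\in H^2_+\text{ rational},\quad\delta>0,
\]
and let $\mathcal T_-=\{f(-\,\cdot):f\in\mathcal T_+\}$. These spaces are dense in $H^2_\pm$. The space $\mathcal D$ is invariant under $U(x)$, $S^{\pm1}$, $\Gamma$ and the fields with test functions in $\mathcal T_\pm$.

Fix a species $a_*$ and a test function $h\in C_0^\infty(O)$, with $\hat h(p)=\int h(x)e^{ip\cdot x}d^2x$. By a \emph{leg} we mean a species $a_j$ together with a momentum $k_j\in\R\setminus\{0\}$. Given an odd number $n$ of legs and signs $\tau_1,\dots,\tau_n$, we define an antisymmetric matrix $K$ with indices $1,\dots,n,*$ by
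\begin{equation}\label{K}
K_{ij}:=\frac{\tau_i}{2\pi i}\,\frac{\delta_{\bar a_ia_j}\,\delta_{-\tau_i,\tau_j}}{k_i+k_j-i0\,\tau_i\sgn k_i},\qquad
K_{j*}:=\delta_{a_ja_*}\,\delta_{\tau_j,+}\,k_j^{\alpha_{a_*}-1}.
\end{equation}
The prescription $i0$ matters only if $k_ik_j<0$, and then $\tau_i\sgn k_i=\tau_j\sgn k_j$. So it is compatible with antisymmetry. Now put
\begin{equation}\label{W}
W^\pm(1,\dots,n):=\hat h\Big(-\sum_jp_{a_j}(k_j)\Big)\sum_{\tau}\operatorname{Pf}(K)\prod_{\substack{a_i\in I_1\\ a_j\in I_2}}G^{a_ia_j}_{\tau_i\tau_j}\big((k_i\pm i0)(k_j\pm i0)\big),
\end{equation}
and $W^\pm:=0$ for even $n$. These kernels are antisymmetric in the legs. We define an odd sesquilinear form $X$ on $\mathcal D\times\mathcal D$ by
\begin{equation}\label{X}
\langle\Omega,\psi_{a_1}(k_1)\cdots\psi_{a_m}(k_m)\,X\,\psi_{a_{m+1}}(k_{m+1})\cdots\psi_{a_n}(k_n)\Omega\rangle:=W^+(1,\dots,n)
\end{equation}
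for $k_1,\dots,k_m<0<k_{m+1},\dots,k_n$. This is well defined. Indeed, in each term of the Pfaffian the singular factors involve disjoint pairs of variables. The remaining factors, multiplied with wave functions from $\mathcal D$, form a Schwartz function which vanishes to infinite order at $k_j=0$. By \eqref{jump}, the form $SXS^*$ is given by \eqref{X} with $W^-$ in place of $W^+$.

\begin{lemma}\label{comm}
Let $O=(W_R+x)\cap(W_L+y)$. As a form on $\mathcal D$, $X$ anticommutes with those generators of $\mM_L(x)$ and $\mM_R(y)$ which are translates of fields with test functions in $\mathcal T_\pm$.
\end{lemma}
\begin{proof}
Consider first an undeformed generator $\psi_a(f)$. Then $f=e^{ip_a\cdot x}f_0$ if $a\in I_1$, and $f=e^{ip_a\cdot y}f_0$ if $a\in I_2$, with $f_0\in\mathcal T_+$. Let $0$ denote the leg $(a,k_0)$. By the canonical anticommutation relations, $(-1)^m$ times the kernel of $\{X,\psi_a(f)\}$ equals
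\begin{equation}\label{anti}
\int_\R f(k_0)W^+(0,1,\dots,n)\,dk_0+\sum_{j=1}^n(-1)^{j-1}\sgn(k_j)\,\delta_{\bar aa_j}f(-k_j)\,W^+(1,\dots,\hat\jmath,\dots,n).
\end{equation}
Expand the Pfaffian in the first term along the row $0$, so that $K_{0j}$ appears with the sign $(-1)^{j-1}$. In each $K_{0j}$ change the denominator to $k_0+k_j+i0$. Since $(s-i0)^{-1}=(s+i0)^{-1}+2\pi i\delta(s)$, this leaves the remainder
\begin{equation}\label{rem}
-\sgn(k_j)\,\delta_{\bar aa_j}\,\delta(k_0+k_j).
\end{equation}
It occurs for exactly one choice of $(\tau_0,\tau_j)$, namely when the leg with positive momentum has $\tau=+$ and the other has $\tau=-$. For this choice the two factors $G$ which connect $0$ and $j$ with any further leg multiply to one. This is \eqref{Gcross} on the boundary of the upper half plane, for either sign of the momentum of that leg. The momenta of $0$ and $j$ also cancel in the argument of $\hat h$. Hence the remainders \eqref{rem} cancel the sum in \eqref{anti}.

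What is left is, as a function of $k_0$, the boundary value of a function holomorphic in the upper half plane. Because $\operatorname{supp}h\subset O$, the product of $\hat h$ with the exponential in $f$ is bounded there. The factors $G$ and $K_{0*}$ grow at most like powers of $|k_0|^{\pm1}$, while $f_0$ decays faster than all such powers. So the integral over $k_0$ vanishes by Cauchy's theorem. (To be precise, replace each $i0$ in the matrix $K$ by $i\delta$, integrate, and let $\delta\to0$.)

For a deformed generator $S^*\psi_a(g)S$ we have to show $\{SXS^*,\psi_a(g)\}=0$. We repeat the argument with $W^-$ and the lower half plane. The remainder is again \eqref{rem}. Now it occurs when the leg with positive momentum has $\tau=-$. The factors $G$ are evaluated on the other side of their cuts, so \eqref{Gcross} applies with the roles of the two legs exchanged.
\end{proof}

\subsection{Convergence}
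We now show that $X\Omega$ and $X^*\Omega$ are vectors in $\mH$. Only legs whose momenta all have the same sign are involved, so $K$ is not singular. Put
\[
E_j:=\alpha_{a_j}|k_j|+\beta_{a_j}/|k_j|,\qquad y_j:=\begin{cases}|k_j|,&\alpha_{a_j}=1,\\ 1/|k_j|,&\alpha_{a_j}=0.\end{cases}
\]
Thus $E_j$ is twice the energy of the leg. We have $y_j\leq E_j$, with equality for massless legs. Let $A_n$ be the modulus of the sum over $\tau$ in \eqref{W}, multiplied by $\prod_j|k_j|^{1/2}$. In $A_n$ a pair of legs carries the weight $\sqrt{y_iy_j}/(y_i+y_j)$, up to a constant. The \emph{unpaired} leg, which is matched with $*$, carries the weight $\sqrt{y_j}$. Condition iii) gives $|k_ik_j|^\epsilon\leq CE_iE_j$ for interacting legs. So by \eqref{Gbound} the factor $G_{ij}$ connecting two legs satisfies
\begin{equation}\label{GE}
|G_{ij}-1|\leq C(E_iE_j)^{1/2}(1+E_iE_j)^C.
\end{equation}
In the next two lemmas $M\geq\max(n,M_0)$, where $M_0$ is a sufficiently large constant, and all $E_j\leq M$. We write
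\[
n(\ell):=\#\{j:y_j\geq Me^{-\ell}\}.
\]
The constants do not depend on $n$, $M$, $\ell$ or the legs.

\begin{lemma}\label{coulomb}
If $\|D\|\leq2$, then $A_n\leq M^{Cn}\exp\big(-c\,n(\ell)^2/\ell^3\big)$ for all $\ell\geq4$.
\end{lemma}
\begin{proof}
It suffices to estimate the contribution of a fixed $\tau$ and a fixed unpaired leg. The factors involving that leg are bounded by $M^{Cn}$, and we discard it. We sort the other legs into classes $s\in I$, putting $j$ into the class $a_j$ if $\tau_j=+$ and into the class $\bar a_j$ if $\tau_j=-$. The matrix $K$ connects exactly the legs of the same class with opposite $\tau$. So the Pfaffian vanishes unless
\begin{equation}\label{neutral}
\sum_{j\in s}\tau_j=0\quad\text{for every }s,
\end{equation}
and in that case it is a product of Cauchy determinants.

Put $\theta_j=\log|k_j|$ for $a_j\in I_1$ and $\theta_j=-\log|k_j|$ for $a_j\in I_2$. Let
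\[
V_+(\theta)=\log|2\sinh(\theta/2)|,\qquad V_-(\theta)=-\log(2\cosh(\theta/2)).
\]
Consider $i\in s\in I_1$ and $j\in s'\in I_2$. By \eqref{F} and \eqref{G}, $\log|G_{ij}|$ equals $-(\nu_{\bar ss'}*V_{-\tau_i\tau_j})(\theta_i-\theta_j)$ plus $\tau_i\tau_j$ times an affine function of $\theta_i-\theta_j$ which depends only on $s,s'$. The affine terms sum to zero by \eqref{neutral}. With Cauchy's formula for the determinants, our contribution is thus at most $e^{Y_1+Y_2}$, where
\[
Y_1=\sum_{s\in I}\ \sum_{\substack{i,j\in s\\ i<j}}V_{\tau_i\tau_j}(\theta_i-\theta_j),\qquad
Y_2=-\sum_{\substack{s\in I_1\\ s'\in I_2}}\ \sum_{\substack{i\in s\\ j\in s'}}(\nu_{\bar ss'}*V_{-\tau_i\tau_j})(\theta_i-\theta_j).
\]

We diagonalize these sums by Fourier transformation. For $0\leq\gamma<\pi$ one has
\begin{equation}\label{fourier}
\log\Big|\cosh\frac{\theta+i\gamma}2\Big|=\int_0^\infty\big(1-\cosh\gamma\kappa\,\cos\kappa\theta\big)\,d\mu(\kappa),\qquad d\mu=\frac{d\kappa}{\kappa\sinh\pi\kappa}.
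\end{equation}
The function $V_+^\gamma(\theta):=\log|2\cosh\frac{\theta+i\gamma}2|$ decreases to $V_+(\theta)$ as $\gamma\uparrow\pi$. Define
\[
R_s(\kappa)=\sum_{j\in s}e^{i\kappa\theta_j},\qquad Q_s(\kappa)=\sum_{j\in s}\tau_je^{i\kappa\theta_j},\qquad |R|^2=\sum_{s\in I}|R_s|^2,\qquad |Q|^2=\sum_{s\in I}|Q_s|^2 .
\]
In $Y_1$ we bound $V_+$ by $V_+^\gamma$ with $\gamma=\pi-1/n$, and we add and subtract the terms $i=j$. Since $V_+^\gamma(0)\geq-\log 2n$, formulas \eqref{fourier} and \eqref{neutral} give
\begin{equation}\label{Y1}
Y_1\leq-\frac12\int_0^\infty\Big(\sinh^2\frac{\gamma\kappa}2\,|R|^2+\cosh^2\frac{\gamma\kappa}2\,|Q|^2\Big)d\mu+n\log2n .
\end{equation}
In $Y_2$ we use \eqref{fourier} and let $\gamma\uparrow\pi$. With $\hat\nu(\kappa)=\int\nu(\theta)e^{-i\kappa\theta}d\theta$, which decays exponentially, we get
\begin{equation}\label{Y2}
Y_2=\sum_{s,s'}\operatorname{Re}\int_0^\infty\hat\nu_{\bar ss'}\Big(\sinh^2\frac{\pi\kappa}2\,R_s\overline{R_{s'}}-\cosh^2\frac{\pi\kappa}2\,Q_s\overline{Q_{s'}}\Big)d\mu .
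\end{equation}

A zero $w$ contributes $|w|^{-i\kappa}\sinh((\pi-\gamma_w)\kappa)/\sinh\pi\kappa$ to $\hat\nu_{ab}$. Choose $\rho\in(0,\pi)$ with $\pi-\gamma_w\leq\rho$ for all zeros. Since $\sinh(x)/x$ increases for $x>0$,
\[
|\hat\nu_{ab}(\kappa)|\leq\lambda(\kappa)N_{ab},\qquad \lambda(\kappa):=\frac{\pi\sinh\rho\kappa}{\rho\sinh\pi\kappa},\qquad N_{ab}:=\sum_w\Big(1-\frac{\gamma_w}\pi\Big).
\]
The function $\lambda$ is integrable and at most one, and $1-\lambda(\kappa)\geq c\kappa^2$ on $[0,1]$. By \eqref{cross} the zeros of $\varphi_{a\bar b}$ are the points $-\bar w$. So $N_{ab}+N_{a\bar b}=D_{ab}$ and $N_{\bar a\bar b}=N_{ab}$. The matrix $N^TN$ has non-negative entries and commutes with charge conjugation. It therefore has a non-negative, conjugation invariant eigenvector $e$ for its largest eigenvalue. For this vector $De=2Ne$, whence $\|N\|\leq\|D\|/2\leq1$. Consequently
\begin{equation}\label{Y2b}
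Y_2\leq\frac12\int_0^\infty\lambda\Big(\sinh^2\frac{\pi\kappa}2\,|R|^2+\cosh^2\frac{\pi\kappa}2\,|Q|^2\Big)d\mu .
\end{equation}
Replacing $\pi$ by $\gamma=\pi-1/n$ inside the bracket changes both hyperbolic factors by at most $\kappa\sinh(\pi\kappa)/2n$. As $|R|,|Q|\leq n$, this costs at most $Cn$. Adding \eqref{Y1} we find
\begin{equation}\label{energy}
Y_1+Y_2\leq Cn\log M-c\int_0^1\kappa^2|R(\kappa)|^2d\kappa .
\end{equation}

It remains to bound the last integral from below. The function $\chi(x)=x^{-3}\sin^4x$ is non-negative for $x>0$ and at least $c$ on $[1,2]$. It is odd and of exponential type $4$, and $x\chi(x)$ is integrable. So $\chi(x)=\int_0^4\sigma(\kappa)\sin(\kappa x)\,d\kappa$ with $|\sigma(\kappa)|\leq C\kappa$. Put $x_j=1+\ell^{-1}\log(M/y_j)\geq1$. Within one class, $\log y_j=\pm\theta_j$ with a common sign. Hence
\[
c\,\#\{j\in s:y_j\geq Me^{-\ell}\}\leq\sum_{j\in s}\chi(x_j)\leq C\int_0^4\kappa|R_s(\kappa/\ell)|\,d\kappa\leq C\ell^{3/2}\Big(\int_0^1\kappa^2|R_s|^2d\kappa\Big)^{1/2}.
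\]
We sum over $s$ and insert the result into \eqref{energy}. The discarded leg changes $n(\ell)$ by at most one, which affects only the constants.
\end{proof}

This bound does not decay when massless legs become soft. Such a decay is not present in the single terms, but only in the sum over $\tau$.

\begin{lemma}\label{soft}
With $n_0:=n(7\log M)$ one has $A_n\leq M^{Cn+Cn_0^2}\prod_jy_j^{1/4}$.
\end{lemma}
\begin{proof}
Call a leg soft if $y_j<M^{-6}$. There are $n_0$ legs which are not soft. A massive leg has $y_j\geq m_{a_j}^2/M$, so soft legs are massless and satisfy $E_j=y_j$. We expand the Pfaffian into at most $n^n$ pairings and fix one of them. Each pair $\pi$ has one free sign $\tau_\pi$, and by \eqref{K} the remaining sum is $\sum_\tau\prod_\pi\tau_\pi\prod G_{ij}$.

Call a pair soft if both its legs are soft, and let $Y_\pi$ be the larger of its two values $y_j$. For each soft pair we introduce a variable $t_\pi\in\C$. Put $t_j=t_\pi$ if $j$ belongs to the soft pair $\pi$, and $t_j=1$ for all other legs. Consider the polynomial
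\[
P(t):=\sum_\tau\prod_\pi\tau_\pi\prod_{i,j}\big(1+t_it_j(G_{ij}-1)\big).
\]
Our sum is $P(1,\dots,1)$. If $t_\pi=0$, then the sum over $\tau_\pi$ vanishes. So $P$ is divisible by the product of all $t_\pi$.

Let $|t_\pi|\leq r_\pi:=M^{-3}Y_\pi^{-1/2}$, and note that $r_\pi>1$. Then $|t_j|^2E_j\leq M^{-6}$ for soft legs and $|t_j|^2E_j\leq M$ for all legs. If $i$ or $j$ is soft, \eqref{GE} gives $|t_it_j(G_{ij}-1)|\leq CM^{-5/2}$. There are at most $n^2\leq M^2$ such factors, so their product is bounded by a constant. The other factors number at most $n_0^2$, and each is bounded by $M^C$. By the maximum principle,
\[
|P(1,\dots,1)|\leq C\,2^nM^{Cn_0^2}\prod_{\pi\text{ soft}}M^3Y_\pi^{1/2}.
\]
The weight of a pair $\pi=\{i,j\}$ is at most $(y_iy_j)^{1/4}Y_\pi^{-1/2}$. For a soft pair the factor $Y_\pi^{-1/2}$ is cancelled by the last estimate, and for any other pair it is at most $M^3$. The unpaired leg has $\sqrt{y_j}\leq M^{1/4}y_j^{1/4}$.
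\end{proof}

\begin{lemma}\label{conv}
Let $\|D\|\leq2$ and $|\hat h(p)|\leq Ce^{-c\sqrt{|p|}}$. Then there are $\xi,\xi^*\in\mH$ with $X(\Phi,\Omega)=\langle\Phi,\xi\rangle$ and $X(\Omega,\Phi)=\langle\xi^*,\Phi\rangle$ for all $\Phi\in\mathcal D$.
\end{lemma}
\begin{proof}
Let $t=c_1(\log M)^{-4}\leq1/4$ and write $A_n=A_n^{1/2}A_n^{1/2-t}A_n^t$. We estimate the first factor by Lemma \ref{coulomb} with $\ell=4n^{1/4}$, the second by Lemma \ref{coulomb} with $7\log M$ in place of $\ell$, and the third by Lemma \ref{soft}. For small $c_1$ the terms with $n_0^2$ in the exponent have a non-positive sum. Therefore
\[
A_n\leq M^{Cn}\exp\big(-c\,n(\ell)^2/\ell^3\big)\prod_j(y_j/M)^{t/4},\qquad\ell=4n^{1/4}.
\]
If $n(\ell)\geq n/2$, the exponential is at most $e^{-cn^{5/4}}$. Otherwise $\prod_j(y_j/M)^{t/8}\leq e^{-tn^{5/4}/4}$. In both cases a factor $\prod_j(y_j/M)^{t/8}$ is left over. Its square has the integral $(4/t)^n\leq M^{Cn}$ with respect to $\prod_jdy_j/y_j$ on $(0,M]^n$. Hence
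\[
\sum_{a_1,\dots,a_n}\int_{\max E_j\leq M}A_n^2\prod_j\frac{dk_j}{|k_j|}\leq M^{Cn}\exp\Big(-\frac{c\,n^{5/4}}{(\log M)^4}\Big).
\]
On the set where $M-1<\max E_j\leq M$ we have $|\hat h|\leq Ce^{-c\sqrt M}$. It follows that the $n$-particle component $\xi_n$ is square integrable for every $n$. For large $n$ we treat the region $\max E_j\leq n^4$ separately and obtain
\[
\|\xi_n\|^2\leq n^{Cn}\exp\Big(-\frac{c\,n^{5/4}}{(\log n)^4}\Big)+\sum_{M>n^4}M^{CM^{1/4}}e^{-c\sqrt M}.
\]
This is summable over $n$. The same bound holds for $\xi^*$.
\end{proof}

\subsection{The Reeh-Schlieder Property}
We are now ready for the first main result.

\begin{theorem}\label{main}
Let the functions $\varphi_{ab}$ satisfy i)--iii) and $\|D\|\leq2$. Then $\Omega$ is cyclic for $\mF(O)$, for every double cone $O$.
\end{theorem}
\begin{proof}
Choose a double cone $O_0$ whose closure lies in $O$, and a species $a_*$. Take a Gevrey function $h\geq0$, $h\neq0$, supported in $O_0$, with the decay required in Lemma \ref{conv}. If its support is small enough, $\hat h$ does not vanish identically on the mass shell of $a_*$.

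Let $\mathcal P$ be the unital $*$-algebra generated by the operators $i\Gamma T$, where $T$ runs through the fields of Lemma \ref{comm} for $O_0$. Then $\mathcal P'=\mF(O_0)$ by \eqref{net}, and $\mathcal P\Omega$ is dense. The form $X$ is odd, so it commutes with $\mathcal P$. This gives
\[
\langle B_1\Omega,B_2\xi\rangle=\langle B_1\xi^*,B_2\Omega\rangle,\qquad B_1,B_2\in\mathcal P.
\]
Hence $B\Omega\mapsto B\xi$ is a well defined operator with a densely defined adjoint. The graph of its closure $\overline X$ is invariant under $B\oplus B$ for all $B\in\mathcal P$. So $\overline X$ is affiliated with $\mF(O_0)$. Cutting it off with the spectral projections of $|\overline X|$ shows that $\xi\in\overline{\mF(O_0)\Omega}$.

Let $\mathcal N$ be the von Neumann algebra generated by all translates of $\mF(O_0)$, and let $\mathcal K=\overline{\mathcal N\Omega}$. By the spectrum condition and the usual Reeh-Schlieder argument, the translates localized in any open set containing a translate of $\overline{O_0}$ already generate $\mathcal K$ from $\Omega$. In particular $\mathcal K\subset\overline{\mF(O)\Omega}$, and $(\mathcal N\cap\mM_R)\Omega$ is dense in $\mathcal K$.

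The space $\mathcal K$ contains $\xi$ and is invariant under the spectral projections of the momentum. If $a_*$ is massive, we project $\xi$ onto the eigenspace of the mass operator for $m_{a_*}$. This leaves only $\xi_1$, since vectors with several particles have no positive mass eigenvalue. If $a_*$ is massless, we project onto the light ray containing its momenta. Then only massless legs of one direction remain. For these all $G$ equal one, so the sum over $\tau$ vanishes for $n\geq3$, and again only $\xi_1$ is left.

The vector $\xi_1$ has species $\bar a_*$. Its wave function is real analytic and not identically zero. Applying functions of the momentum, we see that $\mathcal K$ contains all one-particle vectors of this species. As $a_*$ was arbitrary, it contains the whole one-particle space.

Finally, let $T$ be one of the generators of $\mM_L$. Then $T\Omega$ is a one-particle vector. For even or odd $B\in\mathcal N\cap\mM_R$ we get $TB\Omega=\pm BT\Omega\in\mathcal K$. Thus $\mathcal K$ is invariant under $\mM_L$, and $\mathcal K=\mH$.
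\end{proof}

\section{Scattering States}
\subsection{Asymptotic Completeness}
The scattering states will be defined through the local algebras alone. Since there is no mass gap, we use time averages as in \cite{Buchholz75,Dybalski05}. Let $m\geq0$ be one of the masses, $\omega(p)=\sqrt{p^2+m^2}$ and $g\in C_0^\infty(\R)$. Let $J$ be the smallest interval containing the velocities $p/\omega(p)$, $p\in\operatorname{supp}g$. If $m=0$ we take $g$ supported in one open half line, so that $J=\{1\}$ or $J=\{-1\}$. For an even or odd local operator $A$, with translates $A(t,x)$, put
\[
A_t:=\int dx\,A(t,x)\int\frac{dp}{2\pi}\,g(p)e^{-i\omega(p)t+ipx},\qquad\bar A_T:=\frac1T\int_T^{2T}A_t\,dt .
\]
By the mean ergodic theorem, $\bar A_T\Omega$ converges for $T\to\pm\infty$ to
\[
\eta:=g(P)\,1_{\{H=\omega(P)\}}A\Omega .
\]
For $m>0$ this is a one-particle vector. For $m=0$ it is a \emph{wave}, that is, a state of arbitrarily many massless particles with the same direction.

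Let $f_1,\dots,f_n$ be smooth, compactly supported one-particle wave functions of definite species. We call $\Psi=f_1\wedge\dots\wedge f_n$ \emph{admissible} if their velocity intervals are disjoint from $J$ and from each other, except that several massless $f_j$ may have the same direction. Denote the velocity of the $i$-th particle by $\mathsf v_i$. We define unitaries $W_\out$ and $W_\inc$ on $\mH$ as multiplication by
\begin{equation}\label{moller}
\prod_{\mathsf v_i>\mathsf v_j}\varphi_{a_ia_j}(k_ik_j)^{-1}\qquad\text{and}\qquad\prod_{\mathsf v_i<\mathsf v_j}\varphi_{a_ia_j}(k_ik_j)^{-1},
\end{equation}
respectively, where $a_i\in I_1$ and $a_j\in I_2$.

\begin{theorem}\label{scat}
Under the assumptions of Proposition \ref{main} one has, for all $A$, $g$ and admissible $\Psi$,
\begin{equation}\label{HR}
\lim_{T\to+\infty}\bar A_TW_\out\Psi=W_\out(\eta\wedge\Psi),\qquad\lim_{T\to-\infty}\bar A_TW_\inc\Psi=W_\inc(\eta\wedge\Psi).
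\end{equation}
They are the only bounded operators which fix $\Omega$ and satisfy these relations, so they are the M{\o}ller operators of the net $\mF$. The theory is asymptotically complete, and its S-matrix $W_\out^*W_\inc$ is multiplication by
\begin{equation}\label{Smatrix}
\prod_{a_i\in I_1,\ a_j\in I_2}\varphi_{a_ia_j}(k_ik_j)^{\sgn(\mathsf v_i-\mathsf v_j)}.
\end{equation}
\end{theorem}
\begin{proof}
Define left and right creation operators by
\[
c_L^*(f)=\begin{cases}c_a^*(f),&a\in I_1,\\ S^*c_a^*(f)S,&a\in I_2,\end{cases}\qquad
c_R^*(f)=\begin{cases}S^*c_a^*(f)S,&a\in I_1,\\ c_a^*(f),&a\in I_2.\end{cases}
\]
We treat $T\to+\infty$. Let $B$ be the product which first creates the $f_j$ slower than $J$ by $c_L^*$, in the order of decreasing velocity, and then the faster ones by $c_R^*$, in the order of increasing velocity. A pair of particles from $I_1$ and $I_2$ then acquires the factor $\varphi^{-1}$ exactly if the one from $I_1$ is faster. After reordering the $f_j$ in $\Psi$ accordingly, we have $B\Omega=W_\out\Psi$ and $B\eta=W_\out(\Psi\wedge\eta)$.

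Choose $w_-<J<w_+$ such that $[w_-,w_+]$ does not meet the velocity intervals of the $f_j$, and put $x_\pm=(t,w_\pm t)$ in Cartesian coordinates. By non-stationary phase, $A_t$ differs in norm by $O(t^{-\infty})$ from an element of $\mM_R(x_-)\cap\mM_L(x_+)$. Moreover $\|A_t\|=O(t)$.

The phase of $e^{-ip_a(k)\cdot x_\pm}$ has the derivative $t\,(w_\pm-\mathsf v)\,dP/dk$, and $dP/dk$ is positive on $I_1$ and negative on $I_2$. So for a slow $f_j$ the function $e^{-ip_a\cdot x_-}f_j$ is within $O(t^{-\infty})$ of $H^2_+$ if $a\in I_1$, and of $H^2_-$ if $a\in I_2$. Thus $c_L^*(f_j)$ is within $O(t^{-\infty})$ of an odd element of $\mM_L(x_-)$. In the same way, for a fast $f_j$, $c_R^*(f_j)$ is within $O(t^{-\infty})$ of an odd element of $\mM_R(x_+)$. The graded commutator of $\bar A_T$ and $B$ therefore tends to zero, and
\[
\bar A_TB\Omega\to\pm B\eta=W_\out(\eta\wedge\Psi).
\]
For $T\to-\infty$ the slow and the fast particles exchange their roles.

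By Proposition \ref{main} the vectors $\eta$ are total among the massive one-particle states and the non-vacuum waves. Count each massive particle and each of the two waves as one constituent. The vectors $\eta\wedge\Psi$ in which $\Psi$ has $r$ constituents are then total in the subspace with $r+1$ constituents, because coinciding velocities of massive particles form a null set. By induction on $r$, \eqref{HR} determines $W_\out$ and $W_\inc$ on all of $\mH$. Both are unitary, which is asymptotic completeness. Formula \eqref{Smatrix} follows from \eqref{moller} and condition iii).
\end{proof}

In summary, every set of data satisfying i)--iii) and \eqref{ADE} gives a net $\mF$ with the following properties.
\begin{enumerate}[a)]
\item It is \emph{Poincar\'e covariant} and \emph{graded local}, with positive energy and a unique vacuum.
\item The \emph{Reeh-Schlieder property} holds for double cones of every size.
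\item It is \emph{asymptotically complete}, with the S-matrix \eqref{Smatrix}.
\end{enumerate}
The even part of $\mF$ is a local net of observables. By averaging, the vacuum is cyclic for its double cone algebras in the even subspace.

\subsection{Examples}
\textbf{A neutral particle in a scalar radiation field.} Let $I_1=\{e\}$ with $m_e>0$, and let $I_2=\{l,\bar l,r,\bar r\}$. Here $l$ is a massless left-mover ($\beta_l=0$) and $r$ is a massless right-mover ($\alpha_r=0$). Put
\[
\varphi_{el}(z)=\varphi_{e\bar l}(z)=\frac{1+iz}{1-iz},\qquad\varphi_{er}(z)=\varphi_{e\bar r}(z)=\frac{z-i}{z+i}.
\]
Then $D=(1,1,1,1)$ has norm $2$, and the graph is the extended $D_4$. The massive particle scatters radiation arriving from both sides.

The $U(1)$ groups of $l$ and $r$ commute with $S$ and with the M{\o}ller operators, so we may pass to their fixed point net on the neutral subspace. The neutral waves form the Fock space of the two chiral currents of a massless scalar Boson (see \cite{BT13}). A left-moving one-Boson state has a particle-antiparticle wave function depending only on the sum $q+q'$ of the two momenta. In a collision with $e$ it is multiplied by $\varphi_{el}(kq)\varphi_{e\bar l}(kq')$. This is not a function of $q+q'$ on any open set, since otherwise the phases of both factors would have constant derivatives. So the outgoing state contains components with several Bosons. We obtain an asymptotically complete theory with \emph{inelastic} Compton scattering.

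\medskip\noindent
\textbf{A charged particle.} Let $I_1=\{e,\bar e\}$ and $I_2=\{l,\bar l\}$, with $l$ as before. For any $w$ in the upper half plane put
\[
\varphi_{el}(z)=\frac{1-z/w}{1-z/\bar w},
\]
and define the other functions by \eqref{cross}. Unless $w$ is imaginary, this function is not crossing symmetric, and particles and antiparticles scatter differently. The graph is the extended $A_3$, so both propositions hold for every $m_e\geq0$. For $m_e=0$ the $U(1)\times U(1)$ invariant part is a wedge-local model of the kind constructed in \cite{BT13}, which is thereby strictly local.

\section{Conclusion and Open Questions}
We have used the deformation of charged fields in \cite{Plaschke} to construct local quantum field theories in two dimensions in which massive and massless particles interact and the scattering states are complete. The local operators come from the explicit kernels \eqref{W}. No mass gap is needed, and there is no lower bound on the size of the localization region.

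The formal solution in Lemma \ref{comm} exists for all rational deformation functions satisfying i)--iii). The condition $\|D\|\leq2$ was used only in Lemma \ref{coulomb}, and we have not shown that it is necessary. The Hagedorn behaviour found with the thermodynamic Bethe ansatz \cite{AhnLeClair} suggests that for $\|D\|>2$ small double cones contain no interacting observables.

Our operators are smeared with Gevrey functions. We do not know whether they extend to tempered fields, and we have not determined the scaling limit of the models or related them to a Lagrangian. It would also be interesting to include bound states. Finally, the massive particles keep a sharp mass in all our examples. Whether a similar construction can give a complete scattering theory for infraparticles remains open.

\end{document}
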